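\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title[Positive topological entropy for the Standard Map]{A short proof of positive topological entropy for the Standard Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Oliveira's theorem that the standard map has positive topological entropy. No positive parameter is excluded, and we show that each unstable branch of the principal fixed point meets each stable branch transversally.

The proof rests on a count of the complex heteroclinic orbits whose real part is monotone. By Rouch\'e's theorem their number, with multiplicity, does not depend on the parameter. It is at most two when the parameter is large, and symmetry always supplies two real ones. Hence both are transverse.
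\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of results}
On the torus $T^2=\mathbb R^2/\mathbb Z^2$ consider the standard map
\[
f_\mu(x,y)=\Big(x+y+\frac{\mu}{2\pi}\sin(2\pi x),\; y+\frac{\mu}{2\pi}\sin(2\pi x)\Big).
\]
Translation by $(\frac12,0)$ conjugates $f_\mu$ to $f_{-\mu}$, so we take $\mu>0$ throughout. The \textit{principal fixed point} $p=(0,0)$ is then a saddle. Its eigenvalues are positive, so each of its four branches is invariant.

We prove the following.

\medskip
\noindent\textbf{Theorem.} \textit{For every $\mu>0$:}
\begin{enumerate}
\item \textit{Each unstable branch of $p$ meets each stable branch of $p$ transversally. In particular, all four branches have topologically transverse homoclinic points.}
\item \textit{The topological entropy of $f_\mu$ is positive.}
\item \textit{Some periodic saddle, namely $p$, has transverse homoclinic points.}
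\end{enumerate}
\medskip

This is Theorem \ref{main}. It contains the main theorem of Oliveira \cite{Ol}, where $\mu\neq4$, the crossings in item (1) are only topologically transverse, and the saddle in item (3) is not identified.

In the variable $z=2\pi x$, the orbits of the lift of $f_\mu$ to $\mathbb R^2$ are the real solutions of
\begin{equation}\label{rec}
z_{n+1}-2z_n+z_{n-1}=\mu\sin z_n .
\end{equation}
We allow complex solutions as well. A \textit{kink} is a bounded solution whose real part increases from $0$ to $2\pi$. The theorem follows at once from the next result (Theorem \ref{two}).

\medskip
\noindent\textbf{Theorem.} \textit{For every $\mu>0$ there are exactly two kinks, up to a shift of the index. Both are real, and both are transverse heteroclinic orbits.}
\medskip

The reason is that $\operatorname{Re}\sin z$ has the same sign as $\sin(\operatorname{Re}z)$. So the real part of a kink is convex below $\pi$ and concave above $\pi$, just as for a real orbit. Because of this, kinks can neither appear nor disappear as $\mu$ varies, and it is enough to count them for large $\mu$.

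Section 2 describes the solutions near a fixed point. Section 3 carries out the count, using only the contraction principle and elementary complex analysis. Section 4 returns to the torus, with the help of the inclination lemma and the Birkhoff--Smale theorem.

\subsection{Notation}
A \textit{solution} is a complex sequence $z=(z_n)_{n\in\mathbb Z}$ satisfying \eqref{rec}. It is determined by two consecutive terms. We write $z_n=u_n+iv_n$ and $\Delta w_n=w_{n+1}-2w_n+w_{n-1}$, so that \eqref{rec} becomes
\begin{equation}\label{uv}
\Delta u_n=\mu\cosh v_n\,\sin u_n,\qquad \Delta v_n=\mu\cos u_n\,\sinh v_n .
\end{equation}
The \textit{shifts} $n\mapsto z_{n+k}$ and the \textit{reflections} $n\mapsto 2\pi-z_{k-n}$ of a solution are solutions. The automorphism $\Phi(s,t)=(t,\,2t-s+\mu\sin t)$ of $\mathbb C^2$ sends $(z_{n-1},z_n)$ to $(z_n,z_{n+1})$.

We let $D$ be the open unit disk, $D^*=D\setminus\{0\}$, and $w^\pm=\max(\pm w,0)$. A real sequence is \textit{convex} if $\Delta w_n\ge0$. A bounded convex sequence is nondecreasing if it is indexed by a half-line $n\le m$, and constant if it is indexed by $\mathbb Z$.

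\subsection{A note on earlier work}
The proof in \cite{Ol} continues \cite{OC} and obtains homoclinic points from the theory of prime ends. It then excludes saddle connections by Ushiki's theorem \cite{Us}, finds a topological crossing, gets entropy from the criterion of Burns and Weiss \cite{BW}, and gets item (3) from Katok's theorem \cite{Ka}, which depends on Pesin theory.

There are other approaches. Homoclinic points can be found by reversibility (see \cite{De}, \cite{La}, and also \cite{Fo}), but this leaves the later steps in place. Angenent's theorem on twist maps of zero entropy \cite{An} gives a variational route to item (2) once connections are excluded, and item (3) then again comes from \cite{Ka}. The present proof uses none of these theorems, because it obtains transversality directly.

Transversality at $p$ was known at both ends of the parameter range. For small $\mu$ the angle is exponentially small, and transversality follows from Lazutkin's asymptotic formula \cite{La}, proved by Gelfreich \cite{Ge}; see \cite{BGM} for a recent generalization. For large $\mu$ it follows from the anti-integrable limit of Aubry and Abramovici \cite{AA}. We know of no earlier proof covering all $\mu>0$.

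Several of our ingredients are classical. Lemma \ref{large} is the argument of \cite{AA}, applied to complex orbits. The two symmetric orbits of Lemma \ref{real} are the familiar site-centered and bond-centered kinks of the Frenkel--Kontorova model \cite{BK}. Following the separatrices into the complex domain is the basis of \cite{Us} and \cite{La}. What we add is that the complex orbits with monotone real part form a family whose size is independent of $\mu$.

\section{Preliminaries on complex orbits}

\subsection{Solutions that stay near a fixed point}

\begin{Lemma}\label{tail}
Let $z$ be a solution that is bounded on $n\le m$ and has $|u_n|\le1$ for $n\le m$. Then $u^+,u^-,v^+,v^-$ are convex and nondecreasing on $n\le m$, and tend to $0$ as $n\to-\infty$.

In particular $z_n\to0$ as $n\to-\infty$, and $|z_n|\le|z_m|$ for $n\le m$. If $u_m\ge0$, then $u$ is nonnegative and nondecreasing on $n\le m$.
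\end{Lemma}

\begin{proof}
Let $w$ be one of $\pm u,\pm v$, and let $n<m$. On $[0,1]$ we have $\sin t\ge t/2$ and $\cos t\ge1/2$. So \eqref{uv} gives $\Delta w_n\ge\frac\mu2w_n$ whenever $w_n\ge0$. It follows that $\Delta w^+_n\ge\frac\mu2w^+_n$, this being trivial when $w_n<0$. Thus $w^+$ is convex and bounded, hence nondecreasing and convergent at $-\infty$. Then $\Delta w_n^+\to0$, so the limit is $0$.
\end{proof}

\subsection{The local invariant curves}

\begin{Lemma}\label{chart}
For $\mu>0$ and $a\in D$ there is a unique solution $z(\mu,a)$ with $z_0=a$ and $|z_n|\le1$ for all $n\le0$. Each term $z_n(\mu,a)$ is continuous in $(\mu,a)$, holomorphic in $a$, and real for real $a$. Moreover $z(\mu,0)=0$.
\end{Lemma}

\begin{proof}
For $n<0$ write \eqref{rec} as
\[
z_n=\frac{z_{n-1}+z_{n+1}+\mu(z_n-\sin z_n)}{2+\mu}.
\]
For $|\zeta|\le1$ we have $|\zeta-\sin\zeta|\le\sinh1-1<1$ and $|1-\cos\zeta|\le\cosh1-1<1$. So, with $z_0=a$ fixed, the right side is a contraction of the closed unit ball of bounded sequences $(z_n)_{n<0}$. Its iterates starting from $0$ are continuous in $(\mu,a)$, holomorphic in $a$ and real for real $a$, and they converge locally uniformly in $(\mu,a)$. The terms with $n>0$ are then given by \eqref{rec}.
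\end{proof}

Put $G_\mu(a)=z_{-1}(\mu,a)$, and define two smooth complex curves
\[
\Gamma^u=\{(G_\mu(a),a): a\in D\},\qquad
\Gamma^s=\{(2\pi-b,\,2\pi-G_\mu(b)): b\in D\}.
\]
By Lemmas \ref{tail} and \ref{chart}, a solution has $(z_{m-1},z_m)\in\Gamma^u$ exactly when $|z_n|<1$ for all $n\le m$, and then $z_n\to0$ at $-\infty$. By reflection, it has $(z_m,z_{m+1})\in\Gamma^s$ exactly when $|2\pi-z_n|<1$ for all $n\ge m$, and then $z_n\to2\pi$ at $+\infty$.

So $\Gamma^u$ is a local unstable manifold of $(0,0)$ and $\Gamma^s$ is a local stable manifold of $(2\pi,2\pi)$. We have $\Phi^{-1}(\Gamma^u)\subset\Gamma^u$ and $\Phi(\Gamma^s)\subset\Gamma^s$.

\section{The structure of the set of kinks}

\begin{Definition}
A \textit{kink} is a bounded solution whose real part $u$ is nondecreasing, with limit $0$ at $-\infty$ and limit $2\pi$ at $+\infty$.
\end{Definition}

Shifts and reflections of kinks are kinks. By Lemma \ref{tail} and reflection, a kink tends to $0$ at $-\infty$ and to $2\pi$ at $+\infty$. For the same reason, a kink with $|z_0|<1$ equals $z(\mu,z_0)$, and a kink with $|2\pi-z_N|<1$ has $(z_N,z_{N+1})\in\Gamma^s$.

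Thus every kink has a shift of the form $z(\mu,a)$, and for large $N$ this shift gives a point $(z_N,z_{N+1})$ of $\Phi^{N+1}(\Gamma^u)\cap\Gamma^s$. The \textit{multiplicity} of the kink is the intersection multiplicity of the two curves at that point. It does not depend on the shift or on $N$, because $\Phi$ is biholomorphic, $\Phi^{-1}(\Gamma^u)\subset\Gamma^u$ and $\Phi(\Gamma^s)\subset\Gamma^s$. Explicitly, it is the order of vanishing at $a$ of the holomorphic function $E(\mu,\cdot)$, where
\begin{equation}\label{E}
E(\mu,a)=z_{N+1}(\mu,a)-2\pi+G_\mu\big(2\pi-z_N(\mu,a)\big).
\end{equation}
Here $N\ge1$ is any index with $|2\pi-z_N|<1$. A kink of multiplicity one is called \textit{transverse}.

\begin{Theorem}\label{two}
For every $\mu>0$ there are exactly two kinks up to shift. Both are real and transverse.
\end{Theorem}

The proof occupies the rest of this section.

\subsection{Kinks are strictly monotone and uniformly bounded}

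\begin{Lemma}\label{bounds}
\begin{enumerate}
\item Every kink satisfies $0<u_n<u_{n+1}<2\pi$ for all $n$.
\item Given $\mu_0>0$, there is $C$ such that every kink with parameter $\mu\ge\mu_0$ satisfies $|v_n|\le C$ and $\mu|\sin z_n|\le2\pi+4C$ for all $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $d_n=u_{n+1}-u_n\ge0$, and suppose that $d_m=0$. After a reflection we may assume that $u_m\le\pi$. By \eqref{uv}, $d_n\ge d_{n-1}$ for $n\le m$, so $d_n=0$ for $n\le m$. Hence $u_n=0$ for $n\le m+1$, and \eqref{uv} gives $u\equiv0$. This contradiction proves (1).

Let $M=\sup|v_n|$. Since $|\sin z_n|^2=\sin^2u_n+\sinh^2v_n$, we have
\[
\mu\sinh|v_n|\le\mu|\sin z_n|=|\Delta z_n|\le2\pi+4M .
\]
Therefore $\mu_0\sinh M\le2\pi+4M$, which bounds $M$ in terms of $\mu_0$ and proves (2).
\end{proof}

\subsection{The number of kinks does not depend on the parameter}

Let $A$ be the set of $(\mu,a)\in(0,\infty)\times D^*$ for which $z(\mu,a)$ is a kink, and let $A_\mu=\{a:(\mu,a)\in A\}$.

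\begin{Lemma}\label{analytic}
\begin{enumerate}
\item $A$ is closed in $(0,\infty)\times D^*$.
\item Near each of its points, $A$ is the zero set of the function \eqref{E}.
\item $A_\mu$ has no accumulation point in $D^*$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $(\mu,a)\in(0,\infty)\times D^*$ be a limit of points of $A$. Then $z=z(\mu,a)$ is a termwise limit of kinks. So $u$ is nondecreasing with values in $[0,2\pi]$, and $z$ is bounded by Lemma \ref{bounds}. Also $z_n\to0$ at $-\infty$. Let $\ell$ be the limit of $u_n$ at $+\infty$.

If $\ell\le\pi$, then $u$ is convex and bounded on $\mathbb Z$, so $u\equiv0$. Lemma \ref{tail} now applies for every $m$. It shows that $v^+$ and $v^-$ are convex on $\mathbb Z$, hence constant, hence zero. This contradicts $a\ne0$.

So $\pi<\ell\le2\pi$. Since $\mu|\sin u_n|\le|\Delta u_n|\to0$, we get $\ell=2\pi$, and $z$ is a kink.

(2) By Lemma \ref{bounds}, the finitely many inequalities
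\[
0<u_0<u_1<\dots<u_N<2\pi,\qquad |2\pi-z_N|<1
\]
hold at the given point of $A$, and therefore in a neighborhood of it. There, $E=0$ means that $(z_N,z_{N+1})\in\Gamma^s$, which is true of every kink. Conversely, suppose that $E=0$. Then $z$ is bounded, and Lemma \ref{tail} applies with $m=0$ both to $z$ and to $n\mapsto2\pi-z_{N-n}$. So $u$ is nondecreasing on $n\le0$ and on $n\ge N$, with limits $0$ and $2\pi$. Hence $z$ is a kink.

(3) The set of accumulation points of $A_\mu$ in $D^*$ is closed in $D^*$, and it lies in $A_\mu$ by (1). It is open by (2) and the identity theorem. It does not contain $-\frac12$, since kinks have $u_0>0$. As $D^*$ is connected, this set is empty.
\end{proof}

Let $\nu(\mu)$ be the number of kinks up to shift, counted with multiplicity.

\begin{Proposition}\label{constant}
The function $\nu$ is finite and constant on $(0,\infty)$.
\end{Proposition}

\begin{proof}
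Fix $\mu_0>0$. The set $A_{\mu_0}$ is countable, so we can choose $r\in(0,1)$ such that no term of a kink with parameter $\mu_0$ has modulus $r$.

For any kink, with any parameter, Lemma \ref{tail} shows that $\{n:|z_n|\le r\}$ is a half-line $n\le m$. So exactly one shift of the kink has $|z_0|\le r<|z_1|$. Thus $\nu(\mu)$ is the number of points, with multiplicity, of
\[
B_\mu=\{a\in A_\mu: |a|\le r<|z_1(\mu,a)|\}.
\]

Consider the set
\[
K=\{(\mu,a)\in A: |\mu-\mu_0|\le\mu_0/2,\ |a|\le r\le|z_1(\mu,a)|\}.
\]
The inequalities define a compact set that avoids $a=0$, because $z_1(\mu,0)=0$. So $K$ is compact, by Lemma \ref{analytic}(1). By Lemma \ref{analytic}(3), the slice of $K$ at $\mu_0$ is a finite set $\{a_1,\dots,a_k\}$ of isolated points of $A_{\mu_0}$. By the choice of $r$, each of them satisfies $|a_j|<r<|z_1(\mu_0,a_j)|$.

Take small disjoint closed disks $D_j$ centered at the $a_j$, with $A_{\mu_0}\cap D_j=\{a_j\}$. For $\mu$ near $\mu_0$ the same strict inequalities hold on $D_j$, and $A_\mu\cap D_j$ is the zero set of a function $E_j(\mu,\cdot)$ of the form \eqref{E}. Since $K$ is compact, $B_\mu\subset\bigcup D_j$ for $\mu$ near $\mu_0$.

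Therefore $\nu(\mu)$ is the sum over $j$ of the number of zeros of $E_j(\mu,\cdot)$ in $D_j$. By Rouch\'e's theorem this is finite and constant near $\mu_0$. A locally constant function on $(0,\infty)$ is constant.
\end{proof}

\subsection{There are at most two kinks for large parameters}

\begin{Lemma}\label{large}
If $\mu$ is large enough, then $\nu(\mu)\le2$.
\end{Lemma}

\begin{proof}
By Lemma \ref{bounds}(2), we can take $\mu>8$ so large that each term $z_n$ of each kink is within $\frac12$ of some $\sigma_n\in\{0,\pi,2\pi\}$. The sequence $\sigma$ is nondecreasing and goes from $0$ to $2\pi$.

By \eqref{uv}, the increments $d_n=u_{n+1}-u_n$ are first nondecreasing and then nonincreasing. If $\sigma$ took the value $\pi$ more than once, there would be an increment at least $\pi-1$, later one at most $1$, and later again one at least $\pi-1$. This is impossible. So, up to shift, $\sigma$ is one of the two sequences
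\[
\dots,0,0,2\pi,2\pi,\dots\qquad\text{or}\qquad\dots,0,0,\pi,2\pi,2\pi,\dots
\]
It remains to show that each $\sigma$ comes from at most one kink, and that this kink is transverse. We use the following fact.
\begin{equation}\label{linear}
\text{If $\xi$ is bounded and $\Delta\xi_n=\mu c_n\xi_n$ with all $|c_n|\ge\tfrac12$, then $\xi=0$.}
\end{equation}
Indeed, $\frac\mu2\sup|\xi_n|\le4\sup|\xi_n|$, and $\mu>8$. Note also that $|\cos\zeta-\cos\sigma_n|\le\cosh\frac12-1<\frac12$ when $|\zeta-\sigma_n|\le\frac12$.

If two kinks have the same $\sigma$, apply \eqref{linear} to their difference, with $c_n$ the mean of the cosine on the segment joining their $n$-th terms. The two kinks are therefore equal.

Now suppose that a kink $z=z(\mu,a)$ is not transverse. Put $\xi_n=\partial_az_n(\mu,a)$, so that $\xi_0=1$ and $\Delta\xi_n=\mu\cos(z_n)\,\xi_n$. By Cauchy's estimate, $\xi$ is bounded on $n\le0$. Let $b=2\pi-z_N$, so that $z_{N+n}=2\pi-z_{-n}(\mu,b)$ for all $n$. The condition $\partial_aE=0$ reads $\xi_{N+1}=G_\mu'(b)\,\xi_N$. Hence
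\[
\xi_{N+n}=\xi_N\cdot(\partial_az_{-n})(\mu,b),
\]
because both sides satisfy the same linear recurrence and agree for $n=0,1$. By Cauchy's estimate again, $\xi$ is bounded on $n\ge N$. This contradicts \eqref{linear}.
\end{proof}

\subsection{There are always two real kinks}

\begin{Lemma}\label{real}
For every $\mu>0$ there are two real kinks that are not shifts of one another.
\end{Lemma}

\begin{proof}
For $0\le a<1$ write $z_n(a)=z_n(\mu,a)$. By Lemma \ref{tail}, this real solution is nonnegative and nondecreasing on $n\le0$. By induction in \eqref{rec}, if $z_n(a)\le\pi$ for all $n\le m$, then $z(a)$ is nondecreasing on $n\le m+1$.

The solution $z(\frac12)$ cannot stay in $[0,\pi]$, since it would then be convex and bounded but not constant. So $z_m(\frac12)>\pi$ for some $m\ge1$. Let $a_1\in(0,\frac12)$ be the least positive $a$ with $\max_{0\le n\le m}z_n(a)=\pi$. For $0\le a\le a_1$ the solution $z(a)$ is nondecreasing on $n\le m+1$. Moreover $z_m(a_1)=\pi$, and $z_m(a)<\pi$ for $0\le a<a_1$.

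At $a=a_1$, equation \eqref{rec} gives $z_{m-1}+z_{m+1}=2\pi$. So $z_n$ and $2\pi-z_{2m-n}$ agree for $n=m,m+1$, and hence for all $n$. It follows that $z(a_1)$ is a kink. One of its terms equals $\pi$.

The sum $z_m(a)+z_{m+1}(a)$ vanishes at $a=0$, and it exceeds $2\pi$ at $a=a_1$ by Lemma \ref{bounds}(1). So it equals $2\pi$ at some $a_2\in(0,a_1)$. There $z_n$ and $2\pi-z_{2m+1-n}$ agree for $n=m,m+1$, and hence for all $n$. So $z(a_2)$ is a kink. None of its terms equals $\pi$, because $z_m<\pi<z_{m+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
By Proposition \ref{constant} and Lemma \ref{large}, $\nu(\mu)\le2$ for every $\mu>0$. So the two kinks of Lemma \ref{real} are the only ones up to shift, and each has multiplicity one.
\end{proof}

\section{Homoclinic points and entropy of the standard map}

\begin{Theorem}\label{main}
For every $\mu>0$:
\begin{enumerate}
\item Each unstable branch of $p$ meets each stable branch of $p$ transversally.
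\item The topological entropy of $f_\mu$ is positive.
\item The saddle $p$ has transverse homoclinic points.
\end{enumerate}
\end{Theorem}

We need two textbook facts about a saddle fixed point $p$ of a smooth surface diffeomorphism $f$.

\smallskip
\noindent\textit{The inclination lemma} \cite[Chapter 2, \S7]{PM}. Let $\gamma$ be a smooth arc crossing $W^s(p)$ transversally, and let $J\subset W^u(p)$ be a compact arc. For every $\varepsilon>0$ and all large $n$, the arc $f^n(\gamma)$ contains an arc that is $\varepsilon$-close to $J$ in the $C^1$ topology.

\smallskip
\noindent\textit{The Birkhoff--Smale theorem} \cite[Theorem 6.5.5]{KH}. If $p$ has a transverse homoclinic point, then some iterate $f^k$ has a compact invariant set on which it is conjugate to the full shift on two symbols.

\subsection{All pairs of adjacent branches intersect transversally}

Denote by $W^u_\pm$ and $W^s_\pm$ the branches that issue from $p$ on the side $\pm x>0$.

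The linear map $(s,t)\mapsto\frac1{2\pi}(t,\,t-s)$ conjugates $\Phi|_{\mathbb R^2}$ to the lift of $f_\mu$. It carries the real points of $\Gamma^u$ onto a local unstable manifold of $(0,0)$, and those of $\Gamma^s$ onto a local stable manifold of $(1,0)$. Both fixed points project to $p$.

Take a kink given by Theorem \ref{two}. It is real, it leaves $0$ on the right, and it reaches $2\pi$ from the left. So it projects to an orbit in $W^u_+\cap W^s_-$. The intersection is transverse because $\partial_aE\ne0$. Since $f_\mu$ commutes with $(x,y)\mapsto(-x,-y)$, the branches $W^u_-$ and $W^s_+$ also meet transversally.

Now apply the inclination lemma to an arc $\gamma\subset W^u_+$ through the first intersection and an arc $J\subset W^u_-$ through the second. For large $n$, the arc $f_\mu^n(\gamma)\subset W^u_+$ meets $W^s_+$ transversally. By the same symmetry, $W^u_-$ meets $W^s_-$ transversally. This proves items (1) and (3).

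\subsection{Positive topological entropy}

By item (3) and the Birkhoff--Smale theorem, $h_{top}(f_\mu^k)\ge\log2$ for some $k\ge1$. Hence $h_{top}(f_\mu)\ge\frac1k\log2>0$. This is item (2), and Theorem \ref{main} is proved. \qed

\end{document}
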